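# The Ottaviani–Paoletti conjecture in large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for each $n\ge2$ and all large $d$, the $d$-th Veronese embedding of $\mathbb P^n$ satisfies $N_p$ exactly when $p\le 3d-3$. More generally, we find the first weight-two syzygy of each Veronese module in large degree, confirming the value conjectured by Ein and Lazarsfeld. We also prove $N_{2d}$ for all $n$ and $d$; the previous general bound was $N_{d+1}$.

## 1. Introduction

We work over $\mathbb C$. Let $S=\mathbb C[x_0,\dots,x_n]$, and let $K_{p,q}(n,b;d)$ be the middle homology of
$$\wedge^{p+1}S_d\otimes S_{(q-1)d+b}\to\wedge^{p}S_d\otimes S_{qd+b}\to\wedge^{p-1}S_d\otimes S_{(q+1)d+b}.$$
The $d$-th Veronese ring satisfies $N_p$ if $K_{i,q}(n,0;d)=0$ for $i\le p$ and $q\ge2$.

Chase et al. [C+] determine the Betti numbers of two-dimensional weighted Veronese rings. They note that in higher dimension the classification of $N_p$ is open even for the standard grading. For $n\ge2$ and $d\ge3$, Ottaviani and Paoletti [OP] showed that $N_{3d-2}$ fails, and conjectured that $N_{3d-3}$ holds.

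Let
$$h_b(d)=\binom{d+2}{2}-\binom{d-b-1}{2},$$
the Hilbert function of a plane curve of degree $b+3$. For $d\ge b+3$ one has $K_{p,2}(n,b;d)\ne0$ at $p=h_b(d)-2$ [EL1, EEL]. Ein and Lazarsfeld conjectured that this is the first such $p$ [EL2, Conjecture 2.3].

**Previous results.** Green [G] proved $N_d$, and Bruns, Conca and Römer [BCR] proved $N_{d+1}$. To my knowledge this is the best general bound, even for $n=3$ and $d\gg0$. The Ottaviani–Paoletti conjecture is known for $n=2$ [G, Bi] and for $d=3$ [Vu]; the case $d=4$ is attributed to Vu in [LN]. J. Park [JP] proved that weight-$q$ syzygies vanish for $p$ up to a constant times $d^{q-1}$. For the rows $q=1$ and $q=n$, see [EL1, Ke].

**Theorem A.** *Fix $n\ge2$ and $b\ge0$. For all sufficiently large $d$,*
$$K_{p,2}(n,j;d)=0\quad\text{for all } j\ge b \text{ and } p<h_b(d)-2 .$$
*In particular, there is $d_0(n)$ such that, for $d\ge d_0(n)$, the bundle $\mathcal O_{\mathbb P^n}(d)$ satisfies $N_p$ if and only if $p\le3d-3$.*

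**Theorem B.** *For all $n,d\ge1$, we have $K_{p,1}(n,j;d)=0$ whenever $j\ge d-1$ and $p\le 2j$. In particular, $\mathcal O_{\mathbb P^n}(d)$ satisfies $N_{2d}$.*

As in E. Park [EP], such statements pass to subschemes.

**Corollary C.** *If the ideal sheaf of a closed subscheme $Y\subset\mathbb P^n$ is $d$-regular, then $\mathcal O_Y(d)$ satisfies $N_{2d}$. If also $d\ge d_0(n)$, it satisfies $N_{3d-3}$.*

For example, if a weighted Veronese ring $V_{\mathbf w,m}$ is generated in degree $m$, then $V_{\mathbf w,md}$ satisfies $N_{3d-3}$ for $d\gg0$.

I do not compute $d_0(n)$. Below that threshold the full conjecture is not proved here.

**Outline.** A weight-two syzygy yields a polynomial map, of controlled degree, on the space of hypersurfaces $Y$ of a fixed large degree $k$. Its values are functionals supported on configurations of boundedly many points of $Y$ (§3). These configurations essentially contain the intersection of $Y$ with a curve (§§4–5). Curves of degree greater than $b+3$ force the degree of the map to be too large. Plane curves of degree $b+3$ give exactly the bound $h_b(d)$ (§§6–7). Theorem B has an independent proof (§8).

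## 2. Preliminaries

The groups for $n$ are direct summands of those for $n+1$, so we assume $n\ge3$. Put $X=\mathbb P^n$ and $M=\ker(S_d\otimes\mathcal O\to\mathcal O(d))$. The sequences
$$0\to\wedge^rM\to\wedge^rS_d\otimes\mathcal O\to\wedge^{r-1}M(d)\to0\tag{1}$$
give, for $j\ge0$,
$$K_{p,1}(n,j;d)=H^1(\wedge^{p+1}M(j)),\qquad K_{p,2}(n,j;d)=H^2(\wedge^{p+2}M(j)).$$
Since $M$ is $1$-regular, on any projective space we have Green's bounds
$$H^1(\wedge^rM(j))=0\ \ (r\le j+1),\qquad H^2(\wedge^rM(j))=0\ \ (j\ge0,\ r\le d+2).\tag{2}$$

Taking products of linear forms proves the following fact.

**(J)** If $\sum m_y\le j+1$, then $S_j\to\bigoplus_y\mathcal O_{X,y}/\mathfrak m_y^{m_y}$ is surjective.

## 3. Reduction to boundedly many points

Suppose Theorem A is false. For infinitely many $d$ there are $r<h_b(d)\le(b+3)d$ and $j\ge b$ with $H^2(\wedge^rM(j))\ne0$. Take $j$ maximal, and choose a nonzero functional $\phi$ on this group.

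For $0\ne g\in S_k$, let $Y_g$ be its hypersurface, with connecting map
$$\partial_g:H^1(Y_g,\wedge^rM(j+k))\to H^2(X,\wedge^rM(j)).$$
On $Y_g$, the bundle $M$ is the direct sum of the trivial bundle $gS_{d-k}\otimes\mathcal O$ and the kernel bundle $M_{Y_g}$ of $(S/g)_d$. For $a+e=r$, $f_i\in S_{d-k}$ and $\zeta\in H^1(Y_g,\wedge^aM(j+k))$, put
$$\Phi_a(g;f,\zeta)=\phi\,\partial_g(gf_1\wedge\dots\wedge gf_e\wedge\zeta).$$
This is homogeneous of degree $e-1$ in $g$.

Let $a_k$ be the least $a$ for which $\Phi_a$ is nonzero for some $g\in S_k$. By minimality, $\Phi_{a_k}$ depends on $\zeta$ only through its image in $H^1(\wedge^{a_k}M_{Y_g}(j+k))$.

**Lemma 1.** *Put $C=2n(b+3)$. Then $j\le C$, and $a_k\le Ck$ for $k\le d/2$.*

*Proof.* This adapts the positivity argument of [JP]. On the space of hyperplanes, the bundle $Q$ with fibre $S_1/x$ is semistable of slope $1/n$. So if a homogeneous polynomial functor of degree $w$ applied to $Q$ has a nonzero map to $\mathcal O(m)$, then $w\le nm$.

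By maximality of $j$, the map $\partial_x$ is onto for linear $x$, so $a=a_1$ exists. The spaces $H^1(\wedge^aM_{Y_x}(j+1))$ form a polynomial functor of degree $ad+j+1$ in $Q$, and $\Phi_a$ maps it nontrivially to $\mathcal O(e-1)$. Hence $a\le n(b+3)$. Also $a>j+2$ by (2).

Now let $a=a_k$, and fix $g,\zeta$ such that $\omega=\Phi_a(g;\cdot,\zeta)$ is nonzero on $\wedge^eS_{d-k}$. Let $c$ be least such that $\omega$ is nonzero on
$$\wedge^{e-c}(xS_{d-k-1})\wedge\wedge^cS_{d-k}$$
for some linear $x$. Then $\omega$ induces a nonzero map $\wedge^c\operatorname{Sym}^{d-k}Q\to\mathcal O(e-c)$. Thus $c(d-k)\le ne$, so $c\le C$. The identity $\partial_g\theta=\partial_{xg}(x\theta)$ gives $a_{k+1}\le a_k+c$. ∎

Pass to a subsequence of $d$'s on which $j$ is constant. Since $h_b(d)\le h_j(d)$, we may rename $j$ as $b$, keeping $C$. Put
$$\delta=b+3,\qquad h=h_b.$$
From now on $O(1)$ denotes a bound depending only on $n,b,C$. We fix $k$ large in terms of these, and only then let $d\to\infty$. We may assume that $a=a_k\le Ck$ is independent of $d$.

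Let $Y$ be $X$ or a hypersurface of degree $k$. On $Y^a\times Y$, with points $(y_1,\dots,y_a;y)$, let $J$ be the product of the ideals of the diagonals $y_i=y$. Put
$$\widetilde{\mathcal R}_Y=\operatorname{coker}\Big(S_{b+k}\otimes\mathcal O_{Y^a}\to \mathrm{pr}_*\big((\mathcal O/J)\otimes\mathcal O_Y(b+k)\big)\Big).$$
Its fibre over a cycle $\sum m_yy$ is the cokernel of $S_{b+k}\to\bigoplus\mathcal O_{Y,y}/\mathfrak m_y^{m_y}$.

Let $\mathcal R_Y$ be the alternating part of its direct image on the symmetric power $X^{(a)}$. If $O$ is the coordinate ring of $Y$ in an affine chart, then $\mathcal R_Y$ corresponds to
$$\operatorname{coker}\big(\wedge^{a+1}O\otimes O\to\wedge^aO\otimes (O/S_{b+k})\big),\tag{3}$$
where the map is the Koszul differential. Indeed, the alternating part of $J$ is $\wedge^a_O\ker(O\otimes O\to O)$, which is the image of that differential.

The construction commutes with base change. It gives a sheaf $\mathcal R$ on $X^{(a)}\times\mathbb P$, where $\mathbb P=|\mathcal O_X(k)|$. Let $\pi$ be the projection to $\mathbb P$, let $F$ be the hyperplane class of $\mathbb P$, and let $H$ be the ample class on $X^{(a)}$ descended from $\mathcal O(1,\dots,1)$.

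**Proposition 2.** *For all large $d$ in our sequence there is a nonzero map*
$$\pi_*\mathcal R(dH)\to\mathcal O_{\mathbb P}(r-a-1).$$

*Proof.* By (2), $W=H^1(X,\wedge^aM(b+k))$ surjects onto $H^1(Y_g,\wedge^aM(b+k))$ for every $g$. For $\zeta\in W$, the function $\Phi_a(g;f,\zeta)$ is a polynomial in $g$, because $\partial_g(gf_1\wedge\dots\wedge gf_e)$ is represented, up to sign, by the Koszul cycle
$$\sum(-1)^i\,gf_1\wedge\cdots\widehat{gf_i}\cdots\wedge gf_e\otimes f_i .$$
A suitable $f$ therefore gives a nonzero map $W\otimes\mathcal O_{\mathbb P}\to\mathcal O(r-a-1)$.

For $Y=X$, or $Y$ the generic hypersurface, the Künneth formula and Serre vanishing give, as in [ELY],
$$H^1(M_Y^{\otimes a}(b+k))=H^1\big(J\otimes\mathcal O(d,\dots,d;b+k)\big)=H^0\big(\widetilde{\mathcal R}_Y(d,\dots,d)\big)$$
for $d\gg0$. Take alternating parts. Since $\mathcal R$ is a quotient of the pullback of $\mathcal R_X$, we get a surjection $W\otimes\mathcal O\to\pi_*\mathcal R(dH)$. At the generic point it is the restriction map to $H^1(\wedge^aM_Y(b+k))$. By minimality of $a$, our map kills the kernel generically, hence everywhere. ∎

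## 4. Two properties of general hypersurfaces

**Lemma 3.** *For each positive integer $A$ there is $k_0$ with the following property. If $k\gg0$ and $Y$ is general of degree $k$, then $S_{k_0}\to\mathcal O_{Y,y}/\mathfrak m_y^{Ak_0+1}$ is onto for every $y\in Y$.*

*Proof.* Let $u=(u_1,\dots,u_{n-1})$. Call $\psi\in\mathbb C[[u]]$ *$(A,k_0)$-good* if the polynomials of degree $\le k_0$ in $u,\psi$ span the jets of order $Ak_0$. This is an open condition on finitely many coefficients. By taking products, it passes to multiples of $k_0$.

Consider $\psi=\prod(1+u_i)^{1/q_i}$ with distinct primes $q_i$. Put $q=\prod q_i$ and $1+u_i=e^{v_i}$. The polynomials of degree $\le(n-1)m+nq$ in $u,\psi$ include $e^{\langle\theta,v\rangle}$ for all
$$\theta\in\prod_i\big([q,q+m]\cap q_i^{-1}\mathbb Z\big).$$
By Vandermonde, these span the jets of order $m\min q_i$. So good series exist for arbitrarily large $A$. Adding a polynomial of degree $\le N$ to an $(AN,k_0)$-good series gives an $(A,Nk_0)$-good one. Thus every finite jet extends to a series that is $(A,k_0)$-good for some $k_0$.

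The bad loci for $k_0=m!$ form a decreasing sequence of closed sets, each defined by finitely many coefficients. By the last paragraph, no irreducible component of one lies in all of them. Their codimensions therefore tend to infinity. Choose $k_0$ giving codimension at least $n$.

For $k\gg0$, the hypersurfaces that are smooth at a given point map submersively to the relevant jet space. Since $\dim Y=n-1$, a general $Y$ has no bad point. ∎

**Lemma 4.** *Given $c$, there is $c'$ such that the following holds for $k\gg0$. There is a $GL_{n+1}$-stable open set $U\subset\mathbb P$, with complement of codimension at least two, such that for $g\in U$ every irreducible curve $\Gamma$ of degree $\le c$ meets $Y_g$ in a finite set of at least $k\deg\Gamma-c'$ points.*

*Proof.* These curves form a bounded family. On the normalization of $\Gamma$, the image of $S_k$ has dimension at least $k\deg\Gamma$ minus a constant. The sections that are zero, or have at most $m$ distinct zeros, form a set of dimension at most $m+1$. For large $c'$, the codimension of the bad $g$ for a fixed $\Gamma$ thus exceeds the dimension of the family by at least two. ∎

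In particular, all but a bounded part of the cycle $\Gamma\cdot Y_g$ consists of transversal intersection points.

## 5. The support of $\mathcal R$

Plane curves may be reducible or nonreduced.

**Proposition 5.** *There is $c=O(1)$ such that, for $k\gg0$ and $Y$ general, every $Z\in\operatorname{Supp}\mathcal R_Y$ satisfies one of the following.*

* **(I)** *$Z\ge D\cdot Y$ for a plane curve $D$ of degree $\delta$.*
* **(II)** *$Z+Z'\ge D\cdot Y$ for an effective $1$-cycle $D$ with $\delta<\deg D\le c$ and an effective $0$-cycle $Z'$ of degree $\le c$.*

*Proof.* Write $Z=\sum m_yy$. Let $\Lambda$ be the space of functionals on $\bigoplus\mathcal O_{Y,y}/\mathfrak m_y^{m_y}$ that kill $S_{b+k}$. It is nonzero.

**Step 1: there are $\mu=O(1)$ and a reduced curve $\Gamma$ of degree $O(1)$ with $I_\Gamma^\mu\Lambda=0$.**

Apply Lemma 3 with $A=10C$. Put $\mu=10C(k_0+1)$ and $\epsilon=1/(5\mu)$. Choose $l$ such that $\theta=\binom{l+2}{2}-1$ satisfies $Cl/\theta\le\epsilon/2$.

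Call a finite set *thin* if it imposes at most $\theta$ conditions on $S_l$. A surface imposes more than $\theta$ conditions. So, by Bézout, a thin set lies in the union of a curve of degree $O(1)$ and $O(1)$ points.

Remove thin subsets of size $\ge\epsilon k/4$ from the support $|Z|$ for as long as possible. There are at most $4C/\epsilon$ of them. Let $\Gamma$ be the union of their curves.

Fix $y\in|Z|$. Any $\epsilon k/4$ or more of the remaining points other than $y$ form a set that is not thin. Hence some form of degree $l$ vanishes at $\theta$ of them and not at $y$. Repeat this, then use linear forms for the points left over and for the $O(1)$ removed points off $\Gamma$. We obtain a form $f_1$ of degree $\le\epsilon k$ that vanishes on $|Z|\setminus(\Gamma\cup\{y\})$ and not at $y$.

By Lemma 3, the scheme $\operatorname{Spec}\mathcal O_{Y,z}/\mathfrak m_z^{m_z}$ imposes independent conditions in some degree $\le m_z/A+k_0$. By regularity, it is cut out by forms of degree one more. There are at most $Ck/\mu$ points with $m_z>\mu$. So some form $f_2$ of degree $\le k/5$, nonzero at $y$, vanishes on these schemes for all such $z\ne y$.

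Multiply $f_1^\mu f_2$ by generators of $I_\Gamma^\mu$, which have degree $O(1)$, and then by all forms that bring the degree to $b+k$. The products vanish in $\mathcal O_{Y,z}/\mathfrak m_z^{m_z}$ for $z\ne y$. By Lemma 3 they span the image of $I_\Gamma^\mu$ in $\mathcal O_{Y,y}/\mathfrak m_y^{m_y}$. This proves Step 1.

**Step 2: the cycle $D$.**

Let $\Gamma'$ be the Cohen–Macaulay curve defined by the symbolic power $I_\Gamma^{(\mu)}$. These curves lie in a bounded family. So for $k\gg0$, all sections of the finite-length sheaf $I_\Gamma^{(\mu)}/I_\Gamma^\mu$ lift to $S_{b+k}$, and $\Lambda$ kills $I^{(\mu)}_\Gamma$. The restriction sequence for $\Gamma'\cap Y$ then gives
$$\Lambda\subset H^1(\mathcal O_{\Gamma'}(b))^*=H^0(\omega_{\Gamma'}(-b)).$$
A section $\eta$ acts by $f\mapsto\sum_y\operatorname{Res}_y(f\eta/g)$. A local function $f$ annihilates the component at $y$ exactly when $f\eta\in g\,\omega_{\Gamma',y}$.

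We use the following observation, for any $g$ meeting $\Gamma'$ properly.

**(∗)** Suppose a section $\eta$ of a twist of $\omega_{\Gamma'}$ has nonzero germ at $y\in Y_g$, and $\eta\in g\,\omega_{\Gamma',y}$. Then $y$ is an associated point of $\omega_{\Gamma'}/\mathcal O\eta$.

Indeed, $\eta/g$ is killed by $g$ in the quotient, and is nonzero there by Nakayama's lemma. For bounded twists these quotients form a bounded family, so there are only $O(1)$ such points.

For each component $\Gamma_i$ of $\Gamma$, let $\nu_i$ be least such that $I_{\Gamma_i}^{\nu_i}$ kills $\Lambda$ at the generic point of $\Gamma_i$. Put $D=\sum\nu_i\Gamma_i$.

If $\nu_i>0$, choose $\eta\in\Lambda$ and $f\in I_{\Gamma_i}^{\nu_i-1}$ of degree $O(1)$ with $f\eta$ nonzero along $\Gamma_i$. Applying (∗) to $f\eta$ shows that $m_y\ge\nu_i$ for all but $O(1)$ points of $\Gamma_i\cap Y$. By Lemma 4, (II) holds if $\deg D>\delta$. Assume from now on that $\deg D\le\delta$.

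**Step 3: $D$ is a plane curve of degree $\delta$.**

Take a general $\eta\in\Lambda$ and a general linear form $x$. The functional $\gamma=\operatorname{Res}(\,\cdot\,\eta/x)$ kills $S_{b+1}$. It is supported on the points of $|D|\cap Y_x$, thickened to the multiplicities $\nu_i$, and is nonzero at each of them by (∗). So (J) gives $\deg D\ge b+3$. The same argument applies to each connected component of $D$. Hence $D$ is connected of degree $\delta$.

Suppose $|D|$ is not a line. If a linear form $w$ vanishes at two points of $|D|\cap Y_x$, then $w\gamma$ kills $S_b$ and has total multiplicity at most $b+1$. Thus $w\gamma=0$ by (J). So the general hyperplane section of the connected reduced curve $|D|$ is collinear, and $|D|$ spans a plane.

For $w$ vanishing on that plane, $w\gamma=0$ and (∗) give $w\eta=0$. Viewing $D$ as a plane curve, we conclude that
$$\Lambda=H^0(\omega_D(-b))=H^0(\mathcal O_D).$$

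**Step 4: $Z\ge D\cdot Y$.**

Let $E_y$ be the space of functionals on $\mathcal O_{Y,y}$ that kill a power of $\mathfrak m_y$. By (3), a nonzero functional on the fibre of $\mathcal R_Y$ at $Z$ has the form
$$\psi=\sum\omega_i\otimes\gamma_i\in\Big(\bigotimes_y\wedge^{m_y}E_y\Big)\otimes\Lambda,\qquad \sum\omega_i\wedge f\gamma_i=0\quad\text{for all }f\in O.\tag{4}$$
To see that the last factor is $\Lambda$, consider the symmetric elements $\prod_i(f(y)-f(y_i))$ of $J$. On the fibre they become $\prod_z(f-f(z))^{m_z}$, and these generate $\prod\mathfrak m_z^{m_z}$.

If $|D|$ is not a line, then $\psi=\omega\otimes\gamma$, and $O\gamma$ is dual to $\mathcal O_{D\cap Y}$. By (4), $\omega$ is divisible by $\det(O\gamma)$. Hence $Z\ge D\cdot Y$.

Suppose $D=\delta\ell$ for a line $\ell$. Choose affine coordinates $(t,u)$ with $\ell=\{u=0\}$, on a chart containing $Z$ and $\ell\cap Y$. Let $E=\bigoplus E_m$ be the graded dual of $\mathbb C[u]$. Then
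$$\Lambda\subset H^1\big((\mathcal O/I_\ell^\delta)(b)\big)^*=E_{\delta-1},$$
where $\xi\in E_{\delta-1}$ acts by $f\mapsto\xi(\operatorname{Res}f\,dt/g)$.

If $\ell$ meets $Y$ at $y$ with multiplicity $s$, then $\widehat{\mathcal O}_{Y,y}$ is free over $\mathbb C[[u]]$ on $1,\dots,t^{s-1}$, and the residue pairing is perfect. Thus $E_y=\bigoplus_{i<s}t^iE$.

If $m_y<\delta s$, some nonzero component of $\psi$ has $m<\delta$ factors in one summand $t^iE$. Contract the other factors. This gives a nonzero element of $\wedge^mE\otimes E_{\delta-1}$ satisfying (4) for all $f\in\mathbb C[u]$. It is a functional on the module (3) formed with $\mathbb C[u]$, with $m$ points, and with the polynomials of degree $\le\delta-2$. That module is zero by (J) and Nakayama's lemma, a contradiction. ∎

Fix $U$ as in Lemma 4 for this constant $c$, which we take larger than $\delta$.

## 6. The sheaf $\mathcal R$ along plane curves

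In this section $a=\delta k$. Let $\mathcal M$ be the space of plane curves of degree $\delta$, a projective bundle over the Grassmannian of planes. Define
$$\rho:\mathcal M\times U\to X^{(a)}\times U,\qquad (D,g)\mapsto(D\cdot Y_g,g).$$
Let $\mathcal L$ be the line bundle with fibre
$$\det H^0(\mathcal O_{D\cap Y_g})\otimes \big(H^0(\mathcal O_{D\cap Y_g}(b+k))/S_{b+k}\big).$$

Use the universal resolution $0\to\mathcal O_D(-k)(-F)\to\mathcal O_D\to\mathcal O_{D\cap Y}\to0$. For $d\gg0$, it shows that $\det H^0(\mathcal O_{D\cap Y}(d))$ has degree $h(d-k)=h(d)-a$ in $g$. It also identifies the second factor of $\mathcal L$ with the line $H^1(\mathcal O_D(b))$, twisted by $-F$. Hence
$$\mathcal L\otimes\rho^*\mathcal O(dH)=\mathcal L_d\boxtimes\mathcal O_U(h(d)-a-1)\tag{5}$$
for a line bundle $\mathcal L_d$ on $\mathcal M$.

Restricting functions to $D\cap Y$ kills the relations in (3), by Cramer's rule. This defines a map $\alpha:\mathcal R\to\rho_*\mathcal L$ over $U$.

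**Proposition 6.** *The map $\alpha$ is surjective. For every $D$ there is $g\in U$ such that $\alpha$ is an isomorphism at $(D\cdot Y_g,g)$.*

*Proof.* By (5), the direct images $\pi_*(\rho_*\mathcal L(dH))$ are locally free and commute with base change for $d\gg0$. So $\rho_*\mathcal L$ is flat over $U$ and commutes with base change, and we may work with a fixed $g$. By Lemma 4 and Bézout, $Z=D\cdot Y$ determines the cycle of $D$.

**Curves not supported on a line.** Here $Z$ determines $D$. We show that $\rho$ is an immersion at $D$. Surjectivity of $\alpha$ follows, since its image generates $\mathcal L$.

Take a tangent vector killed by $d\rho$. It deforms each linear equation $w$ of the plane to $w+\varepsilon w'$. The local traces of $w$ on $D\cap Y$ are constant to first order, so $w'$ vanishes at each point of $D\cap Y$. These points span the plane, so the plane does not move.

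The vector is therefore a section $\eta$ of $\mathcal O_D(\delta)$. Where a reduced component of $D$ meets $Y$ transversally, $D\cap Y$ is a divisor on a smooth curve, and its deformations are determined by traces. Thus $\eta\in g\mathcal O_{D,y}$ at $k-O(1)$ points of each component. By (∗), $\eta=0$.

**Curves supported on a line.** Let $Z=\delta\ell\cdot Y$, with coordinates $(t,u)$ as above. A neighbourhood of $\rho^{-1}(Z)\cong\mathbb P^{n-2}$ consists of the curves
$$u=\beta(t)+sv,\qquad G(t,s)=0.$$
Here $v\ne0$ and $\deg\beta\le1$. The polynomial $G$ has total degree $\delta$, is monic of degree $\delta$ in $s$, and has roots summing to zero.

Let $\sigma_l(t)$, for $2\le l\le\delta$, be the complete symmetric functions of these roots. They are arbitrary polynomials of degree $\le l$. The data are taken modulo $(v,\sigma_l)\sim(\lambda v,\lambda^{-l}\sigma_l)$.

The sections of $\mathcal O(j)$ on this neighbourhood form the space $B_j$ of polynomials in $v$ and the coefficients of $\beta,\sigma_l$ whose monomials satisfy
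$$\deg_v=j+\sum_l l\deg_{\sigma_l}.$$
Grade $B_j$ by total degree in $v$ and $\beta$.

Near $\rho^{-1}(Z)$, the monomials $t^is^l$ with $i<k$, $l<\delta$ form a basis of $\mathcal O_{D\cap Y}$. The monomial $t^{k-1}s^{\delta-1}$ spans its quotient by $S_{b+k}$. So $\mathcal L\cong\mathcal O(j_0)$ there, where $j_0=k\binom\delta2+\delta-1$. By the theorem on formal functions, the completion of $\rho_*\mathcal L$ at $Z$ is the completion of $B_{j_0}$.

Filter $\widehat{\mathcal R}_{Y,Z}$ by order in $u$. The associated graded ring of $O$ is $\mathbb C[t,u]/(P)$, where $P(t)=g(t,0)$. Let $\mathcal R_P$ be the summand belonging to $Z$ of the module (3) for this ring. The composite
$$\mathcal R_P\twoheadrightarrow\operatorname{gr}\widehat{\mathcal R}_{Y,Z}\xrightarrow{\operatorname{gr}\alpha}B_{j_0}$$
is the map $\alpha_P$ formed with $P$ in place of $g$. So $\alpha$ is surjective, or bijective, at $Z$ whenever $\alpha_P$ is.

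**Surjectivity of $\alpha_P$.** The polynomial $P$ has at least $\delta+1$ simple roots $\tau$. Symmetric functions of the $\delta$ points over such a root give the coordinates of $\beta(\tau)$, and $w(v)^l\sigma_l(\tau)$ for every linear $w$. These generate the ring $B_0$.

The $B_0$-module $B_{j_0}$ is generated by the forms of degree $j_0$ in $v$. These are spanned by the images of
$$\bigwedge_{i<k,\ l<\delta}t^if_{il}(u)\ \otimes\ t^{k-1}f(u),$$
with $f_{il}$ and $f$ homogeneous of degrees $l$ and $\delta-1$.

**Injectivity when $P$ has distinct roots $\tau_1,\dots,\tau_k$.** Let $u_{ij}\in\mathbb C^{n-1}$, for $1\le j\le\delta$, be the points over $\tau_i$, and let $\mathcal A$ be the polynomial ring in their coordinates. Let $J_i\subset\mathcal A[u]$ be the product of the ideals $(u-u_{ij})$. Then $\mathcal R_P$ is the part of
$$\Big(\bigoplus_i\mathcal A[u]/J_i\Big)\Big/\mathcal A\cdot S_{b+k}$$
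that is alternating in each of the $k$ groups of points.

Write $[f]_i$ for $P'(\tau_i)f$ in the $i$-th summand. By Lagrange interpolation, the relations from $S_{b+k}$ are
$$\sum_i\lambda_i[f]_i=0,\tag{$6_l$}$$
where $f(u)$ is homogeneous of degree $\delta-1+l$, and $\sum\lambda_i\tau_i^m=0$ for $0\le m\le l$.

First impose only the relations with $l\le0$. They kill $[f]_i$ in degrees below $\delta-1$, and make $[f]=[f]_i$ independent of $i$ in degree $\delta-1$. These classes $[f]$ generate over $\mathcal A$. For linear forms $w,w',w_m$, the ideal $J_i$ contains
$$\big(w(u-u_{ij})\,w'(u-u_{ij'})-w'(u-u_{ij})\,w(u-u_{ij'})\big)\prod_{m\ne j,j'}w_m(u-u_{im}).$$
This has degree $\delta-1$ in $u$, and gives
$$w(u_{ij}-u_{ij'})\,[w'f]=w'(u_{ij}-u_{ij'})\,[wf]\qquad(\deg f=\delta-2).$$

These relations symmetrize the tensor factors coming from the differences $u_{ij}-u_{ij'}$ together with those of the generator. So the module is a quotient of the space $\mathcal N$ of polynomials in $\beta_i,s_{ij},v$ with $\sum_js_{ij}=0$ and $\deg_v=\deg_s+\delta-1$, under
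$$u_{ij}=\beta_i+s_{ij}v,\qquad [f]=f(v).$$
It equals $\mathcal N$. The inverse map sends $[f]_i$ to the divided difference of $f(\beta_i+sv)$ at $s_{i1},\dots,s_{i\delta}$, namely
$$\sum_{m\ge0}\sigma_{im}\,\frac{(\partial_v^{\delta-1+m}f)(\beta_i)}{(\delta-1+m)!}.\tag{7}$$
Here $\sigma_{im}$ is the complete symmetric function of degree $m$ in the $s_{ij}$, so $\sigma_{i1}=0$.

Dividing by the Vandermonde determinants identifies the alternating part of $\mathcal N$ with the polynomials in $\beta_i,\sigma_{i2},\dots,\sigma_{i\delta},v$ that satisfy the degree condition defining $B_{j_0}$. We now impose the remaining relations, multiplied by alternating elements of $\mathcal A$.

Relation $(6_1)$ with $f=w^\delta$ gives $w(v)^{\delta-1}w(\sum\lambda_i\beta_i)$. For a vector space $V$ and $j\ge1$, the map
$$\operatorname{Sym}^jV\otimes\operatorname{Sym}^\delta V\to\operatorname{Sym}^{j+\delta-1}V\otimes V,\qquad f\otimes w^\delta\mapsto fw^{\delta-1}\otimes w$$
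is onto, since it has nonzero projection to both Pieri summands. The multipliers have positive degree in $v$, so we obtain all multiples of the coordinates of $\sum\lambda_i\beta_i$. We may therefore put $\beta_i=\beta(\tau_i)$ with $\deg\beta\le1$.

Suppose inductively that $\sigma_{im}=\sigma_m(\tau_i)$, with $\deg\sigma_m\le m$, for $m<l$. In $(6_l)$, the terms of (7) with $m<l$ are polynomials of degree $\le l$ in $\tau_i$, so they cancel. What remains is $f(v)\sum\lambda_i\sigma_{il}$. Hence we may put $\sigma_{il}=\sigma_l(\tau_i)$ with $\deg\sigma_l\le l$.

Thus $\mathcal R_P$ is a graded quotient of $B_{j_0}$. It also surjects onto $B_{j_0}$, whose graded pieces are finite-dimensional. So $\alpha_P$ is bijective.

Finally, the set of $D$ for which $\alpha$ is an isomorphism at no point $(D\cdot Y_g,g)$ is closed and $GL_{n+1}$-stable. If it were nonempty, it would contain a $\delta$-fold line. We have just excluded this. ∎

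## 7. Proof of Theorem A

Call a coherent sheaf $\mathcal F$ on $X^{(a)}\times U$ *negligible* if
$$\operatorname{Hom}(\pi_*\mathcal F(dH),\mathcal O_U(m))=0\quad\text{for }d\gg0\text{ and all }m\le\delta d.$$
Extensions of negligible sheaves are negligible. So are sheaves whose support does not dominate $U$.

**Lemma 7.** *Let $\Sigma\subset X^{(a)}\times U$ be closed. Suppose that through a general point of $U$ there passes a nonconstant map $T=\mathbb P^1\to U$ such that $H-\delta F$ is ample on $\Sigma_T$. Then every coherent sheaf supported on $\Sigma$ is negligible.*

*Proof.* Otherwise choose nonzero maps for infinitely many $d$, and choose $T$ through a very general point, where none of them vanishes. For $d\gg0$ the direct image commutes with restriction to $T$. By Serre vanishing,
$$H^1\big(T,\pi_*\mathcal F_T(dH-\delta dF)\otimes\omega_T\big)=0.$$
By Serre duality there is no nonzero map $\pi_*\mathcal F_T(dH)\to\mathcal O_T(\delta dF)$, a contradiction. ∎

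The lemma applies to two kinds of closed sets.

**(a) The set of pairs $(Z,g)$ satisfying (II).** It is closed because Chow varieties are proper. Let $T\subset U$ be a general pencil, with base locus $B=Y_g\cap Y_{g'}$.

Curves of degree $\le c$ form a family of dimension $m=O(1)$. Each meets $Y_g$ in a finite set, and any $m+1$ points impose independent conditions on $g'$. So each such curve contains at most $m$ points of $B$. By (II) and Lemma 4, every $Z$ in $\Sigma_T$ has at least
$$(\delta+1)k-O(1)\ge(\delta+\tfrac12)k$$
points outside $B$, counted with multiplicity.

Let $T'\to\Sigma_T$ be a complete curve dominating $T$. After a finite cover, its points are given by maps $y_i:T'\to X$. If $y_i(T')\not\subset B$, then $T'\to T$ is given by the ratio of $g(y_i)$ and $g'(y_i)$. So $k\deg y_i^*\mathcal O(1)\ge F\cdot T'$. Summing gives
$$H\cdot T'\ge(\delta+\tfrac12)\,F\cdot T'.$$
The inequality is trivial for curves in fibres. Thus $H-(\delta+\frac12)F$ is nef on $\Sigma_T$. Since $H+F$ is ample, so is $H-\delta F$.

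**(b) A closed set of pairs $(D\cdot Y_g+Z',g)$, with $D\in\mathcal M$, such that no fixed $(D,Z')$ occurs for all $g$.** By (5), $\rho^*H=\Theta+\delta F$ for a class $\Theta$ on $\mathcal M$. Fixing $g$ shows that $\Theta$ is semiample. Let $\overline{\mathcal M}$ be its ample model. Then $\rho$ factors through $\overline{\mathcal M}\times U$.

Let $\Sigma'$ be the preimage of $\Sigma$ in $\overline{\mathcal M}\times X^{(a-\delta k)}\times U$. By Noetherianity, there are finitely many $g_i$ such that no $(D,Z')$ occurs for all of them. The complement of $U$ has codimension at least two, so some rational curve $T\to U$ passes through the $g_i$ and any further given point.

The map $\Sigma'_T\to\overline{\mathcal M}\times X^{(a-\delta k)}$ is then finite, and $H-\delta F$ is the pullback of an ample class. So it is ample on $\Sigma'_T$. Since it is also pulled back under the surjection $\Sigma'_T\to\Sigma_T$, that map is finite and the class is ample on $\Sigma_T$.

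**Conclusion.** Since $r-a-1\le\delta d$, Proposition 2 says that $\mathcal R$ is not negligible.

Suppose $a\ne\delta k$. In case (I), the residual cycle $Z'=Z-D\cdot Y_g$ is nonzero, and it cannot lie on every $Y_g$. By Proposition 5, $\mathcal R$ is supported on a union of sets of types (a) and (b) and a set not dominating $U$. Filtering by powers of their ideals shows that $\mathcal R$ is negligible, a contradiction.

So $a=\delta k$. By Propositions 5 and 6, the same argument shows that $\ker\alpha$ is negligible. Since $\alpha$ is onto, the map of Proposition 2 factors through $\pi_*(\rho_*\mathcal L(dH))$. By (5), we get a nonzero map
$$\mathcal O_U(h(d)-a-1)\to\mathcal O_U(r-a-1).$$
The complement of $U$ has codimension at least two, so $r\ge h(d)$. This contradicts $r<h(d)$ and proves the vanishing.

The statement about $N_p$ follows from $h_0(d)=3d$, the identity $K_{p,q}(n,0;d)=K_{p,2}(n,(q-2)d;d)$, and the failure of $N_{3d-2}$ [OP]. ∎

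## 8. Proof of Theorem B

We use a form of the Penrose transform (see [BE]). Let $G$ be the Grassmannian of lines, with tautological sequence $0\to N\to S_1\otimes\mathcal O\to Q\to0$, where $Q$ has rank two. Let $\mathsf p:\mathbb F\to X$ and $\mathsf q:\mathbb F\to G$ be the projections from the point–line flag variety.

Put $R=\Omega_X(1)$. On $\mathbb F$ we have
$$0\to N\to R\to L\to0,\qquad L=(\det Q)(-1),\qquad \Omega:=\Omega_{\mathbb F/X}=N\otimes L^{-1}.$$
For a homogeneous bundle $E$ on $X$, the relative de Rham differential makes
$$\mathcal P^\bullet(E)=R^1\mathsf q_*(\mathsf p^*E\otimes\wedge^\bullet\Omega)$$
a complex on $G$. Let $\Pi^i(E)$ be its hypercohomology. There is a natural map $\iota:H^1(X,E)\to\Pi^0(E)$. A short exact sequence that splits on every line gives a long exact sequence for $\Pi^\bullet$.

**Lemma 8.** *Let $E=\mathbb S_\lambda R\otimes\mathcal O(j)$ and $l_i=\lambda_i-i$. If some $l_i$ equals $j$, then all $H^i(E)$ and $\Pi^i(E)$ vanish. Otherwise let $t=\#\{i:l_i>j\}$. Then $H^i(E)=0$ for $i\ne t$, and $\Pi^i(E)=0$ for $i>3t-3$. If $t\le1$, then $\iota$ is an isomorphism.*

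*Proof.* Recall Bott's theorem [W]: add $(0,-1,\dots,-n)$ to the weight. A repeated entry gives no cohomology. Otherwise the cohomology is irreducible, in degree equal to the number of inversions. For $E$ the sequence is $(j,l_1,\dots,l_n)$, which gives the claims about $H^i$.

Filter $\mathsf p^*E\otimes\wedge^\bullet\Omega$ by total degree in $L$. By the Leibniz rule this is a filtration by subcomplexes, and its terms split on lines. The associated graded complex is the Chevalley–Eilenberg complex of $\operatorname{Hom}(N,L)$ acting on $\mathbb S_\lambda(L\oplus N)(j)$. By Kostant's theorem [Ko], its cohomology in degree $s$ is
$$L^{\lambda_{s+1}-s}(j)\otimes\mathbb S_{(\lambda_1+1,\dots,\lambda_s+1,\lambda_{s+2},\dots,\lambda_n)}N.$$

Now $R^1\mathsf q_*(L^m(j))$ is $\mathbb S_{(m-1,j+1)}Q$ if $m\ge j+2$, and zero otherwise. So only those $s$ with $l_{s+1}>j$ contribute. Their Bott sequences on $G$ are
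$$(l_{s+1},\,j,\,l_1,\dots,\widehat{l_{s+1}},\dots,l_n).$$
If there is no repetition, this has $s+t-1$ inversions. It contributes in total degree $2s+t-1\le3t-3$.

For $t=0$, both sides of $\iota$ vanish. For $t=1$, both are irreducible, so it suffices to prove injectivity. The quotient $E'=L^{\lambda_1}(j)\otimes\mathbb S_{(\lambda_2,\dots,\lambda_n)}N$ of $\mathsf p^*E$ satisfies $R\mathsf p_*E'=E$ and $\mathsf q_*E'=0$. Hence $H^1(X,E)\to H^0(R^1\mathsf q_*E')$ is bijective. It factors through $\iota$. ∎

Let $E=\wedge^rM(j)$, with $j\ge d-1$ and $r\le2j+1$. We must show that $H^1(E)=0$. On a line, $M$ is the sum of $\mathcal O(-1)^{\oplus d}$ and a trivial bundle, while $\Omega$ is a sum of copies of $\mathcal O(1)$. Therefore $\mathcal P^\bullet(E)=0$.

Consider the Koszul resolution
$$\cdots\to\wedge^2R\otimes S_{d-2}\to R\otimes S_{d-1}\to M\to0.$$
On a line its terms are sums of $\mathcal O$ and $\mathcal O(-1)$. So are its syzygy bundles, each being a quotient of one term and a subbundle of the next. Thus it splits on every line.

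The alternating part of its $r$-th tensor power, twisted by $\mathcal O(j)$, is a resolution $E_\bullet\to E$ that splits on every line. Each $E_m$ is a sum of bundles $\mathbb S_\lambda R(j)$ with $|\lambda|=r+m$.

If a summand of $E_m$ has $t\ge2$, then $r+m\ge t(j+t+1)$, so
$$m\ge(t-2)j+t^2+t-1\ge3t-1.$$
Lemma 8 now gives three facts.

1. $H^{m+1}(E_m)=0$ for $m\ge1$. Hence $H^1(E_0)\to H^1(E)$ is onto.
2. $\Pi^i(E_{i+1})=0$ for $i\ge1$. Since $\Pi^0(E)=0$, the map $\Pi^0(E_1)\to\Pi^0(E_0)$ is onto.
3. $\iota$ is an isomorphism for $E_0$ and $E_1$.

By 2 and 3, $H^1(E_1)\to H^1(E_0)$ is onto. With 1, this gives $H^1(E)=0$. ∎

## 9. Proof of Corollary C

Let $p=2d$, or let $p=3d-3$ with $d\ge d_0(n)$. Theorems A and B give $H^1(\wedge^rM(j))=0$ for $r\le p+1$ and $j\ge d$. Repeated use of (1) then gives
$$H^{2+i}(\wedge^rM(j-i))=0\qquad(r\le p+1,\ i,j\ge0).$$
The sheaf $I_Y$ has a resolution whose $i$-th term is a sum of copies of $\mathcal O(-d-i)$. So $H^2(I_Y\otimes\wedge^rM(md))=0$, and hence $H^1(Y,\wedge^rM(md))=0$, for $m\ge1$ and $r\le p+1$.

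The kernel bundle of $\mathcal O_Y(d)$ is a direct summand of $M|_Y$, so it satisfies the same vanishing. This is the standard sufficient condition for $N_p$. ∎
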